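# Fully dynamic $k$-vertex connectivity in polylogarithmic worst-case time

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $k$, we give a data structure that maintains an undirected graph under edge insertions and deletions and finds a minimum vertex separator between two query vertices whenever one of size at most $k$ exists. It also answers connectivity queries under $k$ vertex failures and maintains the vertex connectivity of the whole graph up to $k+1$. Every operation takes $\log^{O(k^2)} n$ worst-case time. The data structure is randomized and is correct with high probability against an adaptive adversary.

The best previous worst-case bound for biconnectivity was $\tilde O(\sqrt n)$. For triconnectivity and beyond, the published fully dynamic bounds for general graphs are polynomial in $n$, even with amortization.

We use a hierarchy of $O(\log n)$ sparsifiers. In such hierarchies the number of changes usually grows by a factor on every level. In ours, a change branches only when it guesses one more vertex of the separator, which can happen at most $k$ times.

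## 1 Introduction

The vertex connectivity $\kappa(s,t)$ is the maximum number of internally disjoint paths between $s$ and $t$. For nonadjacent $s$ and $t$, it equals the smallest number of other vertices whose removal separates them. We study how to maintain small separators while edges are inserted and deleted.

Holm, Nadara, Rotenberg and Sokołowski [15] showed that cutvertices can be maintained deterministically in $\tilde O(\log^2 n)$ amortized time, where in this instance the tilde hides only $\log\log n$ factors. Two basic questions remain. Can *every* operation take polylogarithmic time? And can polylogarithmic time be achieved for separators of more than one vertex? We answer both affirmatively with one data structure.

**Theorem 1.** *Fix $k\ge1$. There is a randomized data structure for an initially edgeless $n$-vertex simple graph $G$ that supports the following operations:*

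- *$\mathrm{Insert}(v,w)$ and $\mathrm{Delete}(e)$;*
- *$\mathrm{MinSeparator}(s,t)$: for nonadjacent $s\neq t$, return a minimum $s$–$t$ vertex separator, or report that $\kappa(s,t)>k$;*
- *$\mathrm{ConnectedAvoiding}(s,t,X)$: for a set $X$ of at most $k$ vertices, decide whether $s$ and $t$ are connected in $G-X$;*
- *$\mathrm{VertexConnectivity}()$: return $\min\{\kappa(G),k+1\}$.*

*Each operation takes $\log^{O(k^2)}n$ worst-case time. Over any polynomial number of operations chosen by an adaptive adversary, all answers are correct with high probability. Given an upper bound $m$ on the number of edges present at any time, the initialization time and the space are $(n+m)\log^{O(k^2)}n$.*

Biconnectivity is the case $k=1$, and triconnectivity is the case $k=2$. For adjacent vertices, we obtain $\min\{\kappa(s,t),k+1\}$ by deleting their edge temporarily. The $\mathrm{NextCutVertex}$ query of [15] follows by binary search on the $s$–$t$ path of a spanning forest: find the first vertex that a cutvertex separates from $s$, and return its predecessor.

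We have not optimized the exponent. For $k=1$, the amortized bound of [15] is much smaller than ours, and it is deterministic.

**History of fully dynamic vertex connectivity.** Polylogarithmic amortized bounds for biconnectivity go back to Henzinger and King [13] and Holm, de Lichtenberg and Thorup [14]. The worst-case bound has remained at $\tilde O(\sqrt n)$ [12]. Eppstein, Galil, Italiano and Nissenzweig [10] maintain 3-vertex and 4-vertex connectivity in $O(n)$ and $O(n\alpha(n))$ time, respectively. Sankowski [24] tests $k$-connectivity in $O(n^{1.575}+k^2n)$ time. The absence of a polylogarithmic bound for triconnectivity is noted in [6].

With insertions only, Adena, Kern, Henzinger and Rutschmann [1] maintain $\kappa=\kappa(G)$ in $O(\kappa^4\log^2n)$ amortized time. They also show that, under the OMv conjecture, polylogarithmic time is impossible for unbounded $\kappa$.

More is known for edge cuts. Polylogarithmic worst-case time was achieved for connectivity in [18, 21]. Meierhans, Probst Gutenberg and Yeh [23] recently achieved it for minimum spanning forests and 2-edge connectivity, and they list worst-case biconnectivity as open even with subpolynomial time. For edge cuts of any constant size, subpolynomial worst-case bounds are due to Jin and Sun [16] and Jin, Sun and Thorup [17].

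### 1.1 Technical Overview

Time is counted in operations, including queries. An edge that is deleted and inserted again counts as a new edge. The symbol $G$ always denotes the present graph.

**Stages and requests.** We keep *stages* $0,\dots,L$, where $L=O(\log n)$. Stage $i$ consists of a forest $F_i$ on $V$, a set $A_i$ of further edges, and a set $U_i\subseteq V$ of vertices that a separator may use. The graph $G_i=(V,F_i\cup A_i)$ is a subgraph of $G$. The *size* of the stage is $|A_i|+|U_i|$. Stage $0$ has $F_0=\emptyset$, $A_0=E(G)$ and $U_0=V$. We write $F_i(\tau)$, $G_i(\tau)$ and $U_i(\tau)$ for the values at time $\tau$.

During an operation, a stage receives the deleted edge, if there is one, and a set of *requests*. A request *names* a bounded number of vertices. At each stage it comes with messages of two kinds:

- an *announcement* is an edge of $G$;
- an *exposure* is a pair $(x,W)$ with $x\in V$, $W\subseteq V$ and $|W|\le k$. Informally, it asks that $x$ remain attached to the sparsified graph if the vertices of $W$ fail.

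The stage removes the deleted edge, adds the named vertices to $U_i$, and adds each announced edge to $A_i$ unless $G_i$ already contains it. A stage changes in no other way.

Stage $0$ receives one request per operation. It is called a *root* and has depth $0$. The root of a query names the vertices in the query. The root of $\mathrm{Insert}(v,w)$ announces $vw$ and carries the exposures $(v,\emptyset)$ and $(w,\emptyset)$. The root of a deletion starts with no messages.

**Levels.** *Level* $i$ takes a snapshot of stage $i$ at a time $\tau_i$, where $\tau_0\le\tau_1\le\cdots$. It determines the contents of stage $i+1$ at time $\tau_i$. From then on, it translates what stage $i$ receives into what stage $i+1$ receives.

A level forwards all requests and announcements, and it may add messages. It may also give *children* to a request of depth less than $k$. A child is a request whose depth is one larger, and it names a single vertex of $U_i(\tau_i)$.

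**Lemma 2.** *There is $B=\log^{O(k^2)}n$ such that the following holds on every level $i<L$.*

1. *If stage $i$ has size $\mu$ at time $\tau_i$, then level $i$ is built in time $(\mu+1)B$, and stage $i+1$ starts with size at most $\mu/4$.*
2. *Level $i$ processes each operation in time $B$, and each operation increases the size of stage $i+1$ by at most $B$.*

The essential point is that $B$ does not grow with $i$. Each level consists of an edge structure and a vertex structure.

**Removing edges.** The edge structure discards edges that are redundant under $k$ failures. The difficult case is a small tree whose neighbors all have high degree. There may be too many such trees to keep them attached. When a new edge reaches one, we attach the tree to a neighbor $z$ and pass the exposure to $z$. A second neighbor is needed only if $z$ fails, so that branch adds $z$ to $W$. An exposure therefore has at most $(L+1)^k$ descendants at any stage.

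Let $\tau$ be a time in the life of stage $i$. Let $\mathcal R$ be a set of requests that reached stage $i$ after $\tau$, including all roots of that period. A vertex is *available* if it lies in $U_i(\tau)$ or is named by a request in $\mathcal R$. Let $G_i[\tau,\mathcal R]$ consist of the edges of $G$ that lie in $G_i(\tau)$ or were announced at stage $i$ by a request in $\mathcal R$.

**Lemma 3.** *Suppose that $|X|\le k$ and all vertices of $X\cup\{s,t\}$ are available. If $X$ separates $s$ from $t$ in $G_i[\tau,\mathcal R]$, then it separates them in $G$.*

The freedom to choose $\mathcal R$ lets the analysis ignore all requests that come from wrong guesses.

**Removing separator vertices.** The vertex structure keeps only a small fraction of $U_i$. Far from all changes, a separator can be moved onto the kept vertices. Near a change, the relevant separator vertices lie in a set of polylogarithmic size, and each member of this set receives a child request. For a fixed separator, only chains of requests naming distinct vertices of that separator matter. Depth $k$ is therefore enough.

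**Lemma 4.** *Suppose the present operation is a query naming $s$ and $t$. If a set of $j\le k$ vertices separates $s$ from $t$ in $G$, then so does a subset of $U_L$ of size at most $j$.*

**Origins of the ingredients.** The hierarchy of periodically rebuilt graphs, with changes passed directly to all smaller graphs, follows [14, 21, 23]. Spanning forests of random induced subgraphs were used for vertex faults in [8, 11]. Representing a component by one surviving neighbor appears in vertex-failure oracles [9]. Our clusters are vertex analogues of the well-linked sets of [4, 7]. Combining such sparsifiers with expander pruning and local cut enumeration is due to Jin and Sun [16]. The new ingredients are the two bounded branching processes and the proofs that they suffice.

## 2 Preliminaries

We treat $k$ as a constant and assume $n\ge k+2$. From now on, $\tilde O$ hides powers of $\log n$ whose exponents do not depend on $k$. Logarithms and failure probabilities always refer to $n$, also on smaller graphs. We write $N(S)$ for the set of neighbors of $S$ outside $S$. A set that separates $s$ from $t$ contains neither of them.

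A *coloring* assigns $0$, $1$ or $*$ to each vertex. Vertices colored $*$ are *stars*. A coloring is *proper* on an edge unless the endpoints have colors $0$ and $1$.

We use four known results.

- **Spanning forests [23].** A minimum spanning forest can be maintained in $\tilde O(1)$ worst-case time per update, with high probability against an adaptive adversary. With distinct weights, a deletion brings at most one new edge into the forest. In multigraphs we keep one representative of each class of parallel edges.
- **Expander pruning [22].** In a graph with $M$ edges and conductance $\phi$, up to $\tilde\Omega(\phi M)$ edge deletions can be processed deterministically. Each deletion takes $\tilde O(\phi^{-2})$ time and prunes $\tilde O(\phi^{-2})$ vertices. The unpruned vertices always induce a graph of conductance $\tilde\Omega(\phi)$.
- **The cut-matching game [19].** A randomized near-linear-time player proposes $O(\log^2n)$ bisections of a set of even size, one at a time. Whichever perfect matching across each bisection is given in reply, the union of the matchings has edge expansion $\Omega(1)$ with high probability.
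- **Important separators [5, 20].** For vertices $v,r$ and an integer $p$, there is a family of at most $4^p$ $v$–$r$ separators of size at most $p$ with the following property. For every $v$–$r$ separator $Z$ of size at most $p$, some member $Z'$ leaves reachable from $v$ every vertex that $Z$ leaves reachable.

**Lemma 5.** *Let a graph of maximum degree $\tilde O(1)$ and conductance $1/\tilde O(1)$ undergo edge deletions. We can maintain a shrinking set of* active *vertices, initially all vertices, in $\tilde O(1)$ time and with $\tilde O(1)$ deactivations per deletion, so that the following holds. If $x$ remaining edges cross a bipartition of the vertices, then one side has $\tilde O(x)$ active vertices.*

*Proof.* Deactivate every vertex that is pruned or becomes isolated among the unpruned vertices. The conductance bound gives the claim. After each deletion, also deactivate $\tilde O(1)$ arbitrary vertices, so that none is active once the deletion budget is exhausted. ∎

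### 2.1 Snapshots and kernels

Each $F_i$ is stored in dynamic trees with worst-case bounds [2, 25]. A stage lives in a persistent memory, implemented as a balanced tree with path copying. This costs a logarithmic factor and lets us take a modifiable copy of a stage in constant time.

Consider a snapshot $(F,A,U)$ of size $\mu$. Its *terminals* are the vertices of $U$ and the endpoints of the edges of $A$. In each tree of $F$, take the minimal subtree containing its terminals. The terminals and the vertices of degree at least three in these subtrees are the *vertex nodes*. Contract each maximal path of other vertices in these subtrees to a *path node*, and add the edges of $A$. The result is the *kernel* $K$.

The kernel has $O(\mu)$ nodes and edges, and each of its edges is an edge of the snapshot. A path node has exactly two neighbors, both vertex nodes.

The *region* of a node is the component of $F-E(K)$ that contains it. The regions partition the trees of $F$ that have terminals. Vertices in other trees have no region.

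We build $K$ in $\tilde O(\mu)$ time, as in the superedge construction of [14]. Insert the terminals one at a time, marking the subtrees built so far and finding where each new terminal meets them. Cutting the edges of $K$ in a copy of $F$ then lets us find the region of any vertex in $\tilde O(1)$ time.

## 3 Level structure

This section derives Theorem 1, except for $\mathrm{VertexConnectivity}$, from Lemmas 2–4.

**Rebuilding.** Let $L=\lceil\log_2(n+m)\rceil+1$ and $p_i=2^{L-1-i}$. Divide time into *epochs* $(a,a+p_i]$ of level $i$, where $a$ is a multiple of $p_i$. Each epoch has its own instance of level $i$. For $i>0$, its input is the stage produced by the instance of level $i-1$ whose epoch contains its own.

The instance takes its snapshot at time $a-2p_i$. During the next $p_i$ operations, it is built and then processes the input that has accumulated. It is up to date from time $a-p_i$ until it is discarded at time $a+p_i$. An instance that depends on it takes its snapshot no earlier than $a-2p_{i+1}=a-p_i$, so the schedule is consistent. Instances whose snapshots would be taken at or before time $0$ are built during initialization.

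By induction, stage $i$ always has size at most $12Bp_i$. This holds for stage $0$, and Lemma 2 bounds the size of stage $i+1$ by
$$\tfrac14\cdot12Bp_i+3p_iB=12Bp_{i+1}.$$

An instance therefore needs $O(B^2)$ time per operation. Each level has $O(1)$ live instances, so the total is $O(LB^2)$ per operation. An instance of level $i$ allocates $O(p_iB^2)$ cells in its lifetime. Reclaiming unused cells gradually by reference counting gives the space bound.

**Queries.** A query first sends its root through the hierarchy. It then uses the instances whose epochs contain the present time. They form a chain of levels as in Section 1.1. Stage $L$ has size $O(B)$, so we can build its kernel from scratch.

For $\mathrm{MinSeparator}$, a maximum flow in this kernel finds a smallest subset of $U_L$ that separates $s$ from $t$ in $G_L$. If it has at most $k$ vertices, it separates them in $G$, by Lemma 3 with $\tau$ the present time. Conversely, if $\kappa(s,t)\le k$, then Lemma 4 and $G_L\subseteq G$ show that it has at most $\kappa(s,t)$ vertices.

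For $\mathrm{ConnectedAvoiding}$, the root names $X\cup\{s,t\}$. By Lemma 3, a search in the kernel gives the answer.

**Randomness.** Apart from the spanning forests of [23], randomness is used only when a level is built. It consists of fresh bits applied to a fixed snapshot. If the construction succeeds, its guarantees hold for every future sequence of operations. A union bound therefore covers adaptive adversaries. In the rest of the paper we assume that all randomized steps succeed.

## 4 Edge structure

Fix a level $i$ with snapshot $(F,A,U)$ of size $\mu$ and kernel $K$. The vertex structure of Section 5 supplies a set $U^\circ\subseteq U$ and creates the child requests. This section works for any such choices.

### 4.1 Contents of the data structure

Let $d=\Theta(\log n)$, with a constant to be fixed later. A vertex is *big* if it is incident to more than $d$ edges of $A$, and *small* otherwise. Extend $F$ to a forest $F'$ by greedily adding edges of $A$ whose endpoints are both small. We set $F_{i+1}(\tau_i)=F'$. Each level raises degrees in the forest by at most $d$, so all these forests have maximum degree at most $Ld$.

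**Pieces.** The edges of $K$ that lie in $F'$ form a forest on the nodes of $K$. Split each of its trees with at least $d$ nodes into subtrees with between $d$ and $O(Ld^2)$ nodes. Leave the other trees whole. A *piece* is the union of the regions of one resulting tree, and it spans a subtree of $F'$.

The *edges of a piece* are the edges of $A\setminus F'$ with a small endpoint in it. A piece has $\tilde O(1)$ edges.

A piece is *tiny* if it has fewer than $d$ nodes and no big vertex. A tiny piece is a whole tree of $F'$. By the maximality of $F'$, every edge of $A$ leaving it ends at a big vertex.

**The piece graph.** The multigraph $J$ has a node for each piece and a node for each big vertex. For a vertex $x$ in a piece, let $\nu(x)=x$ if $x$ is big, and let $\nu(x)$ be its piece otherwise. Each edge $xy\in A\setminus F'$ with $\nu(x)\ne\nu(y)$ joins $\nu(x)$ and $\nu(y)$ in $J$. In addition, a *tie* joins each big vertex to its own piece. Only $O(\mu/d)$ nodes of $J$ are not tiny pieces, and no two tiny pieces are adjacent.

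Choose $\lambda=O(\log n)$ induced subgraphs of $J$, keeping each node independently with probability $1/2$. With high probability they have this property:

> $(\dagger)$ For any at most three nodes and any at most $2k+2$ other nodes, some chosen subgraph contains the former and avoids the latter.

We maintain a spanning forest of each subgraph. An edge is *selected* if, in one of these forests, it is a forest edge that is not incident to a tiny leaf.

Each forest selects $O(\mu/d)$ edges. To see this, root each nontrivial tree at a non-tiny node. Every tiny non-leaf then has a non-tiny child. A deletion from $J$ makes $O(\lambda)$ edges newly selected.

**The next stage.** We set $U_{i+1}(\tau_i)=U^\circ$. The set $A_{i+1}(\tau_i)$ consists of the selected edges other than ties, together with the edges of all pieces that meet $U^\circ$. Stage $i+1$ thus starts with size
$$O(\lambda\mu/d)+\tilde O(|U^\circ|).\tag{1}$$

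### 4.2 Processing an operation

A request *restores* an edge $xy$ by announcing it at stage $i+1$ and sending the exposures $(x,\emptyset)$ and $(y,\emptyset)$ there. Ties and deleted edges are skipped. Besides forwarding all requests and announcements, the level takes the following steps in order.

1. If an edge of $G$ is deleted, remove it from $J$ if it is there. Any piece containing one of its endpoints becomes *broken*, and all edges of $J$ at that piece are removed. The root restores the edges of these pieces and all newly selected edges.
2. Each request, incoming or newly created, restores the edges of every piece that contains a vertex it names.
3. Each incoming exposure $(x,W)$ is handled by $\mathrm{Pass}(x,W)$. The resulting messages belong to the same request as the exposure.

The procedure $\mathrm{Pass}(x,W)$ has two cases.

- Suppose $x$ lies in an unbroken tiny piece that has an edge $yz$ to a big vertex $z\notin W$. Choose one such edge. Announce $yz$ and send the exposure $(z,W)$ to stage $i+1$. If $|W|<k$, also call $\mathrm{Pass}(x,W\cup\{z\})$.
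- Otherwise, send $(x,W)$ to stage $i+1$.

In the first case the endpoint $y$ is not exposed. Exposing it would let the number of exposures double on every level.

### 4.3 Proof of Lemma 3

Fix $X$, $s$ and $t$, and assume that $s$ and $t$ are connected in $G-X$. Consider a request $r$ issued at time $\theta$. With respect to $r$ and stage $i$, a vertex $x$ is

- *exposed* if stage $i$ received an exposure $(x,W)$ of $r$ with $W\subseteq X$;
- *safe* if the tree of $F_i(\theta)$ containing $x$ also contains a vertex of $X\cup\{s,t\}$, or an endpoint of an edge deleted after $\theta$.

A *link* of $r$ at stage $i$ is a walk in $G-X$ that uses only edges of $F_i$ and edges announced by $r$ at stage $i$, and each of whose ends is exposed or safe. All edges of a link of a request in $\mathcal R$ lie in $G_i[\tau,\mathcal R]$. The following claim therefore implies the lemma.

**Claim 6.** *Under the availability hypothesis of Lemma 3, $s$ and $t$ are joined in $G-X$ by a concatenation of edges of $G_i(\tau)$ and links at stage $i$ of requests in $\mathcal R$.*

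*Proof.* At stage $0$, every edge of $G-X$ inserted after $\tau$ is a link of its root. Assume the claim for stage $i$, and let $\tau$ and $\mathcal R$ be given for stage $i+1$.

We may assume $\tau=\tau_i$. Otherwise, add to $\mathcal R$ all requests that reached stage $i+1$ during $(\tau_i,\tau]$. This preserves availability, and the links of the added requests consist of edges of $G_{i+1}(\tau)$.

Both $U^\circ$ and the vertices named by children created on level $i$ lie in $U_i(\tau_i)$. So the induction hypothesis applies to $\tau_i$ and those requests of $\mathcal R$ that reached stage $i$. It joins $s$ to $t$ by links at stage $i$ and paths in
$$H=(G_i(\tau_i)\cap G)-X.$$

Call a piece *damaged* if it is now broken or meets $X\cup\{s,t\}$. An undamaged piece spans a subtree of the present $F_{i+1}$ that avoids $X$, and all its edges still exist. Call a tiny piece *hidden* if it is undamaged and has an edge to a big vertex outside $X$. Neither $s$ nor $t$ lies in a hidden piece.

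*Step 1: the links.* We turn each link into a link at stage $i+1$ whose ends lie outside hidden pieces. Each end moves only within its component of $H$. Let $x$ be an end of a link of a request issued at time $\theta$.

If $x$ is safe at stage $i$, it is safe at stage $i+1$, because $F_i(\theta)\subseteq F_{i+1}(\theta)$. A tiny piece containing $x$ contains its whole tree in $F_i(\theta)$, and so is damaged.

Otherwise $x$ is exposed, say by $(x,W)$ with $W\subseteq X$. If $x$ does not lie in a tiny piece that was unbroken at time $\theta$, the exposure is forwarded, and $x$ is not in a hidden piece.

Suppose that $x$ does lie in such a piece $P$. Then $P$ is a tree of $F_{i+1}(\theta)$. If $P$ is damaged, $x$ is safe at stage $i+1$. If $P$ is undamaged, follow the recursion of $\mathrm{Pass}$ as long as the chosen vertex $z$ lies in $X$. The recursive call is made each time, since $z\in X\setminus W$ implies $|W|<k$. The inclusion $W\subseteq X$ is preserved. There are two possible outcomes.

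- An edge $yz$ with $z\notin X$ is chosen. Extend the link by the tree path from $x$ to $y$ and the announced edge $yz$. The new end $z$ is exposed at stage $i+1$. It is big, so it lies in no tiny piece.
- Every big neighbor of $P$ lies in $W\subseteq X$. Then $P$ is not hidden, and $x$ is exposed at stage $i+1$.

*Step 2: the paths.* Call an edge of $G-X$ *usable* if it lies in $G_{i+1}(\tau_i)$ or was restored on level $i$ by a request in $\mathcal R$. In the latter case the edge is itself a link. The following edges of $G-X$ are usable:

- the edges of $F'$;
- the currently selected edges, since $\mathcal R$ contains all roots;
- the edges of damaged pieces, since $\mathcal R$ contains all roots and $X\cup\{s,t\}$ is available.

It remains to replace any path of $H$ with ends outside hidden pieces by a walk of usable edges.

Call a node of $J$ *good* if it is an undamaged piece or a big vertex outside $X$. Broken pieces are isolated in $J$, and at most $2k+2$ other nodes fail to be good.

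Suppose that two good non-tiny nodes are adjacent in $J$, or have a common good tiny neighbor. By $(\dagger)$, one of the forests joins them by a path of good nodes. No node of this path is a tiny leaf, so all its edges are selected. Expanding the pieces into their trees gives a usable walk. A tie needs no edge in this walk, as the big vertex lies in its piece.

Now consider an edge $xy$ of the path in $H$ that is neither in $F'$ nor an edge of a damaged piece. Both $\nu(x)$ and $\nu(y)$ are good. If they are equal, use the tree of that piece. If they are distinct and non-tiny, use the preceding paragraph. In the remaining case, $xy$ joins an undamaged tiny piece to a big vertex outside $X$, so the piece is hidden. The path must enter and leave this piece through big vertices, and the preceding paragraph replaces the whole passage. ∎

## 5 Vertex structure

We continue with level $i$, its snapshot $(F,A,U)$ of size $\mu$, and its kernel $K$. Let $\varepsilon=\Theta(\log^{-c}n)$, where $c$ and the leading constant are fixed in Section 5.4. In bounds of the form $\tilde O(\varepsilon\mu)$, the hidden factor does not depend on $\varepsilon$.

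An edge of $K$ is *dead* if it has been deleted from $G$, or if it is incident to a path node whose path has lost an edge. A deletion from $G$ kills at most two edges of $K$.

### 5.1 Parts

We first split $K$ into parts in which every small separation is unbalanced. The construction is a standard use of the cut-matching game with vertex capacities; compare [3].

A *route* from an edge $e$ to an edge $f$ is a sequence $e=e_0,v_1,e_1,\dots,v_r,e_r=f$ in which $v_j$ is a common endpoint of $e_{j-1}$ and $e_j$.

**Lemma 7.** *In $\tilde O(\mu)$ time we can partition $E(K)$ into* parts*, and find for each part $Q$ a* witness graph *with vertex set $Q$, such that:*

1. *the nodes lying in several parts have $O(\varepsilon\mu)$ incidences with parts in total;*
2. *each witness has maximum degree $O(\log^2n)$ and conductance $\Omega(\log^{-4}n)$;*
3. *all but $\varepsilon|Q|$ witness edges $ef$ are assigned a route from $e$ to $f$ within $Q$, and every node lies on at most $\gamma=\tilde O(1)$ routes of $Q$.*

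*Proof.* Start with $Q=E(K)$. Play the cut-matching game on two copies of each edge of $Q$. Let $\eta=\Theta(\varepsilon/\log^2n)$ and $h=\Theta(\log n/(\eta\varepsilon))$.

To answer a bisection, form the incidence network of the edges and nodes of $Q$. Copies on one side are unit sources, and copies on the other side are unit sinks. Nodes have capacity $\gamma=h^2$, modeled by the usual splitting into two vertices. Using at most $h$ blocking flows, augment until no augmenting path of length at most $h$ remains. The flow has total length at most $h|Q|$, so at most $|Q|/h$ nodes are saturated.

If at most $\eta|Q|$ sources are unmatched, decompose the flow into routes and complete the matching by edges without routes. If this happens in every round, declare $Q$ a part. Its witness is the union of the matchings, after identifying the two copies of each edge and discarding loops and parallel edges. Properties 2 and 3 follow.

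Otherwise, let $Q_j$ be the set of edges at residual distance at most $j$ from the super-source. For $1\le j<h$, both $Q_j$ and $Q\setminus Q_j$ have at least $\eta|Q|/2$ edges. The edges at an unsaturated node are either all unreachable or have distances differing by at most three. Such a node is therefore shared by $Q_j$ and $Q\setminus Q_j$ for at most three values of $j$. Hence some $j$ gives $O(|Q|/h)$ shared nodes. Recurse on its two sides.

The recursion has depth $O(\log n/\eta)$, and each depth creates $O(\mu/h)$ incidences of shared nodes. This proves property 1 and the time bound. ∎

Apply Lemma 5 to each witness. Its vertices are edges of $K$, so we speak of *active edges* of $K$. At the start, delete the witness edges that have no route. This deactivates $\tilde O(\varepsilon\mu)$ edges of $K$.

When an edge of $K$ dies, deactivate it and delete the at most $2\gamma$ witness edges whose routes contain it. Each operation thus deactivates $\tilde O(1)$ edges.

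**Lemma 8.** *There is $q=\tilde O(1)$ with the following property. Let a coloring of $K$ have at most $k$ stars and be proper on all edges that are not dead. Then in each part, for one of the colors $0$ and $1$, at most $q$ active edges have an endpoint of that color.*

*Proof.* Let $E_0$ be the set of edges of the part with an endpoint of color $0$. A route that leaves $E_0$ and contains no dead edge must pass through a star. Thus at most $k\gamma$ remaining witness edges leave $E_0$. By Lemma 5, either $E_0$ or its complement has $\tilde O(k\gamma)$ active edges. Every active edge with an endpoint of color $1$ lies in the complement. ∎

### 5.2 Clusters

A node is *heavy* if it lies in several parts, has degree above $1/\varepsilon$ in $K$, or is incident to an edge that was deactivated at the start. Other nodes are *light*. Heavy nodes have $\tilde O(\varepsilon\mu)$ incidences with parts. A node is *eligible* if it is heavy or belongs to $U$.

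We need the following local search.

**Lemma 9.** *Given a subgraph $C$ of $K$ and a node $x$, we can compute a set $\Gamma_C(x)$ in time $\log^{O(k)}n$ with the following property. Let $Y$ be any set of at most $k$ nodes. Consider a path in $C$ from $x$ on which every node, except possibly the last, either is a light node of $Y$ or lies in a component of $C-Y$ met by at most $q$ edges of $C$. Then the last node of the path belongs to $\Gamma_C(x)$.*

*Proof.* Branch over states $(Y',v)$, starting from $(\emptyset,x)$. If $v\notin Y'$, search from $v$ without continuing past nodes of $Y'$, and stop after $q+1$ edges. If $v\in Y'$ is light, list its neighbors. A *move* either adds a discovered node, possibly $v$ itself, to $Y'$, or replaces $v$ by a discovered node. Let $\Gamma_C(x)$ consist of all nodes $v$ reached within $3k+1$ moves. Each state has $O(q+1/\varepsilon)$ moves.

We follow the given path while keeping $Y'\subseteq Y$. At a node of $Y$, add it to $Y'$ if necessary and step to the next node. At a node outside $Y$, add any discovered node of $Y\setminus Y'$ to $Y'$. If none is discovered, the search has found the entire component of $C-Y$ and its neighbors. Then move to the next node of $Y$ on the path, or to the end of the path. This takes at most $k$ additions and $2k+1$ other moves. ∎

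We now partition the initially active edges into *clusters*, which we view as subgraphs. Each part contains at most one cluster called its *core*. The other clusters are *fringes* and have at most $q$ edges each. An isolated node of $K$ is a fringe by itself.

Some eligible nodes are designated as *portals*. They include all heavy nodes and all nodes that lie in several clusters. Thus a non-portal lies in exactly one cluster, which contains all its edges. The *weight* $\omega$ is $k+1$ on heavy nodes, $1$ on light portals, and $0$ on non-portals.

Call a set $M$ of nodes of a core $C$ *bad* if

- at most $q$ edges of $C$ meet $M$;
- $N_C(M)$ consists of at most $k$ nodes, all eligible; and
- $\omega(M)$ exceeds the number of non-portals in $N_C(M)$.

**Lemma 10.** *In time $\mu\log^{O(k^2)}n$ we can find clusters with $\tilde O(\varepsilon\mu)$ portals such that:*

**(a)** *no core has a bad set;*

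**(b)** *in every proper coloring of a fringe with at most $k$ stars, all eligible, one of the colors $0$ and $1$ has total weight at most the number of non-portal stars.*

*Proof.* Initially the active edges of each part form its core, and the portals are the heavy nodes. The total weight of the clusters is $\tilde O(\varepsilon\mu)$. We show that it grows by only a constant factor.

*Cores.* While a core $C$ has a bad set $M$, move the edges meeting $M$ into a new fringe and make all nodes of $Y=N_C(M)$ portals. If $Y$ contained $\sigma$ non-portals, the weight of the core drops by at least $\omega(M)-\sigma\ge1$. The new fringe has weight at most $\omega(M)+k(k+1)=O(\omega(M)-\sigma)$. So the total weight of the fringes is within a constant factor of the initial weight.

To find bad sets, call $M$ *joined* if $M$ and its non-portal neighbors induce a connected subgraph. Every bad set contains a joined bad set, because the weight inequality must hold for one component of that subgraph. If $M$ is a joined bad set and $x\in M$, then $M\cup N_C(M)\subseteq\Gamma_C(x)$.

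Moreover, a bad set $M$ is a union of components of $C-N_C(M)$, and some union of at most $k+1$ of them is also bad. Thus, if $x$ lies in a joined bad set, we can find a bad set in time $|\Gamma_C(x)|^{O(k)}$ by trying all candidates for the neighborhood and all such unions.

Keep a list of nodes to test, initially all nodes. Remove a node when its test finds nothing. After creating a fringe, add to the list the nodes of $Y$ and the neighbors of the light nodes of $Y$. A joined bad set that avoids these nodes was already a joined bad set before the step. Hence every joined bad set always contains a listed node. There are $O(\mu)$ steps and $\tilde O(\mu)$ tests.

*Fringes.* Suppose a coloring violates (b) in a fringe of weight $w$. Split the fringe into the edges with an endpoint of color $0$ and the remaining edges, and make all stars portals. The two new weights satisfy
$$w_0,w_1\le w-1,\qquad w_0+w_1\le w+k(k+1).$$

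Put $b=k(k+1)+1$. Let $\psi(w)=2^w$ for $w\le b$, and let $\psi(w)=2^b(1+w-b)$ for $w\ge b$. Then $\psi(w_0)+\psi(w_1)\le\psi(w)$, by the following cases.

- If $w\le b$, use the first inequality.
- If $w_0,w_1\ge b$, use the second.
- Otherwise one term is at most $2^b=\psi(w)-\psi(w-1)$, and the other is at most $\psi(w-1)$.

Since $w\le\psi(w)\le2^bw$ for $w\ge1$, repeated splitting increases the total weight by a constant factor. A violation is found in time $q^{O(k)}$ by trying all sets of stars and all choices of at most $k+1$ components for color $0$. ∎

We let $U^\circ$ be the set of portals that belong to $U$. From now on the portals and the node sets of the clusters are fixed. The *current core* consists of the nodes of a core and those of its edges that are still active.

### 5.3 Creating requests

A request arriving at stage $i$ *touches* the nodes whose regions contain a vertex it names or an endpoint of an edge it announces at stage $i$. A root also touches the nodes whose regions contain an endpoint of the deleted edge, and the endpoints of all edges deactivated in this operation. Whenever a path node is touched, its two neighbors are touched as well.

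A request *visits* the pair $(C,v)$ for every light node $v$ it touches and every cluster $C$ containing $v$. A root also visits $(C,v)$ when an edge of $C$ at $v$ is deactivated, even if $v$ is heavy.

A visit to a fringe *chooses* all nodes of $U$ in the fringe. A visit to $(C,v)$, where $C$ is a core, chooses $U\cap\Gamma_C(v)$. This set is computed in the current core after all deactivations of the operation. A request of depth less than $k$ gets one child for each vertex it chooses, whether or not that vertex already belongs to $U_{i+1}$.

*Proof of Lemma 4.* Call a request *consistent* with a set $X$ if it is a root, or if it and its non-root ancestors name distinct vertices of $X$. We show by induction on $i$ that $G$ has an $s$–$t$ separator $X$ with $|X|\le j$ such that:

> $(\ddagger)$ Every vertex of $X$ belongs to the initial set $U_i$, or is named by a request that is consistent with $X$ and reached stage $i$.

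For $i=0$ this is trivial, and for $i=L$ it gives the lemma. Assume it holds for $i$.

Let $\mathcal R$ be the set of requests consistent with $X$ that reached stage $i$ after $\tau_i$. Every vertex of $X$ outside $U=U_i(\tau_i)$ is named by a request in $\mathcal R$, and so are $s$ and $t$. Below, the words *touched*, *visited* and *chosen* refer only to requests in $\mathcal R$.

*Step 1: coloring the kernel.* Color the vertices of $X$ with $*$, the component of $s$ in $G-X$ with $0$, and all other vertices with $1$. A vertex node inherits its color. A path node is a star if its path meets $X$, and otherwise takes the color of any vertex on its path.

This coloring of $K$ has at most $k$ stars and is proper on the edges that are not dead. An untouched region meets $X$ at most in its own node, which then belongs to $U$. In particular, every untouched star is in $U$.

*Step 2: recoloring.* We process the clusters one at a time. The coloring stays proper on the edges that are not dead, and the number of stars never increases. Only untouched light nodes change color, and a portal can change only to $*$. New stars are always light portals, and hence belong to $U$. After a cluster is processed, each of its non-portal stars in $U$ will be chosen.

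A visited fringe needs no change. An unvisited fringe has no dead edge and no touched light node, so all its stars are eligible. By (b), the weight of one color is at most the number of non-portal stars, and hence at most $k$. The portals of that color are therefore light. Turn them into stars, and give all non-portals of the fringe the other color.

Now consider a core $C$. By Lemma 8, there is a color $a\in\{0,1\}$ met by at most $q$ of its active edges. Consider the subgraph of the current core induced by the nodes of color $a$ and the non-portal stars. We treat each component $P$ of this subgraph separately.

- *Some pair $(C,v)$ with $v\in P$ was visited.* Take the latest such visit. No edge of $C$ at $P$ has been deactivated since, as that would have caused a visit by a root. So the nodes of $P$ had the same edges in the core then as they have now. Apply Lemma 9 with $Y$ the set of stars. It gives $P\subseteq\Gamma_C(v)$, so all nodes of $P\cap U$ were chosen. We leave $P$ unchanged.

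- *No such pair was visited.* Then no edge of $C$ at $P$ has ever been deactivated, and the light nodes of $P$ are untouched. Let $M$ be the set of nodes of color $a$ in $P$. Its neighbors in the initial core are stars, and each is a portal or an untouched node of $P$. They are therefore eligible. By (a), $\omega(M)$ is at most the number of stars in $P$, so the portals in $M$ are light. Turn them into stars, and give all non-portals of $P$ the color $1-a$. The coloring remains proper, because every neighbor of these non-portals outside $P$ is a star or has color $1-a$.

*Step 3: returning to $G$.* Let $X'$ consist of $X\setminus U$ and the nodes of $U$ that are now stars. Only nodes of $U$ have become or ceased to be stars, so $|X'|\le|X|$.

Define a new coloring of $V$ as follows. Vertices in touched regions, and vertices without a region, keep their colors. An untouched region takes the color of its node, unless that node is a star. In that case the node is a vertex of $U$; it gets $*$, and the rest of its region gets $0$. The stars of this coloring are exactly $X'$, and $s$ and $t$ keep the colors $0$ and $1$.

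This coloring is proper on $G_i[\tau_i,\mathcal R]$, as we check for each type of edge.

- It is proper by construction on the edges of $F$ inside a region or outside all regions.
- The endpoints of an edge announced by a request in $\mathcal R$ keep their colors. So do the endpoints of an edge of $K$ between two touched nodes.
- An edge of $K$ with an untouched end is not dead, and neither end is a touched path node. Its endpoints therefore have the colors of their nodes, and Step 2 applies.

Thus $X'$ separates $s$ from $t$ in $G_i[\tau_i,\mathcal R]$. All vertices of $X'\cup\{s,t\}$ are available. By Lemma 3, $X'$ separates $s$ from $t$ in $G$.

*Step 4: the invariant.* The vertices named by requests in $\mathcal R$ kept their colors, so these requests are consistent with $X'$. They also reached stage $i+1$. This proves $(\ddagger)$ at stage $i+1$ for the vertices of $X'\setminus U$.

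A vertex $z\in X'\cap U$ is either a portal, and so lies in $U^\circ$, or was chosen by some $r\in\mathcal R$. In the latter case, we are done if $r$ or one of its ancestors names $z$. Otherwise, $z$ and the vertices named by $r$ and its ancestors other than the root are distinct members of $X'$. Hence $r$ has depth less than $k$, and its child naming $z$ is consistent with $X'$. ∎

### 5.4 Proof of Lemma 2

By (1) and Lemma 10, stage $i+1$ starts with size $O(\lambda\mu/d)+\tilde O(\varepsilon\mu)$. First choose $d$ so that the first term is at most $\mu/8$. Then choose $\varepsilon$ so that the second term is at most $\mu/8$. The construction time follows from Section 2.1, Section 4.1 and Lemmas 7 and 10. The parameters $d$, $\varepsilon$ and $q$ depend only on $n$ and $k$, and not on the number of messages.

Fix a request. It restores $\tilde O(1)$ edges on each level, so it starts $\tilde O(1)$ exposures over all levels. A descendant of one of these exposures at a later stage is determined by the number of vertices added to $W$ on each level. These numbers sum to at most $k$, so there are at most $(L+1)^k$ descendants per stage. Each causes at most $k+1$ announcements on the next level. The request therefore has $\log^{O(k)}n$ messages at every stage, including all forwarded announcements.

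It follows that the request makes $\log^{O(k)}n$ visits on each level, since a light node lies in at most $1/\varepsilon$ clusters. Each visit chooses $\log^{O(k)}n$ vertices. So the request has $\log^{O(k)}n$ children over all $L$ levels.

The requests of one operation form a tree of depth at most $k$. Hence the number of requests and messages at any stage is $\log^{O(k^2)}n$, and so is the time to process them. ∎

## 6 Global connectivity structure

It remains to implement $\mathrm{VertexConnectivity}$. We show how to decide whether $\kappa(G)>j$ for a fixed $j\in\{0,\dots,k\}$, using a constant number of the other operations per update. We run one copy for each $j$. Looking for new cuts at the endpoints of updated edges is a familiar idea for edge connectivity; see [17]. The task here is to bound the backlog of such endpoints in the worst case.

**Description of the data structure.** Fix a set $T_0$ of $j+1$ vertices. We maintain a set $T\subseteq V\setminus T_0$ of *suspects* with the following invariant:

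> Every nonempty set $S$ with $|N(S)|\le j$ meets $T_0\cup T$.

Initially $T=V\setminus T_0$. After each update, its endpoints outside $T_0$ become suspects. This preserves the invariant. In addition to $G$, we maintain the graph $G^+$ obtained by adding an apex adjacent to $T_0\cup T$.

To *check* a suspect $t$, delete its edge to the apex and ask whether at most $j$ vertices separate $t$ from the apex. If not, remove $t$ from $T$, which preserves the invariant. If so, reinsert the edge and say that $t$ *survives*.

For a survivor $t$, let $S_t$ be its component after the separator is removed. We call $S_t$ its *certificate*; it is used only in the analysis. It is connected, has at most $j$ neighbors, and meets $T_0\cup T$ only in $t$. A certificate is *intact* until an update has an endpoint in it. An intact certificate shows that $\kappa(G)\le j$, since some vertex of $T_0$ lies outside $S_t\cup N(S_t)$.

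Put $f=1+(j+1)4^{j+1}$. Checks are made in *passes*. A pass starts immediately after an update. It checks the suspects present at that moment, at a rate of $16(f+1)$ per update, beginning at once. When it is finished, the next pass starts after the following update.

Let $\ell_a\ge1$ be the number of updates spanned by pass $a$. We regard the initialization as pass $0$, with $\ell_0=1$, in which all suspects survive with singleton certificates.

**Lemma 11.** *At any time, a vertex $v$ lies in at most $f$ intact certificates of one pass.*

*Proof.* Add to $G$ an apex adjacent to the survivors of the pass. A certificate $S_t$ contains no other survivor of its pass. So if $S_t$ is intact and $v\in S_t\setminus\{t\}$, then $N(S_t)\cup\{t\}$ separates $v$ from the apex.

Since $S_t$ is connected, $t$ has a neighbor that remains reachable from $v$. Some important separator of size at most $j+1$ leaves that neighbor reachable. It must contain $t$, because $t$ is adjacent to the apex. These important separators have at most $f-1$ vertices in total. The case $t=v$ adds one more certificate. ∎

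**Lemma 12.** *If $\kappa(G)>j$ at some time during pass $p$, then $\ell_p=1$.*

*Proof.* Suppose that $\ell_p\ge2$. At the time in question no certificate is intact. By Lemma 11, an update spoils at most $2f$ certificates of any one pass, and it creates at most two suspects. Hence, for every $a<p$, pass $a+1$ starts with at most
$$(2f+2)\sum_{b=a}^{p}\ell_b$$
suspects. If $\ell_{a+1}\ge2$, it starts with more than $16(f+1)(\ell_{a+1}-1)\ge8(f+1)\ell_{a+1}$ suspects. In that case
$$4\ell_{a+1}<\sum_{b=a}^{p}\ell_b.$$

We deduce $\ell_a>2\ell_{a+1}$ for all $a<p$ by downward induction. Indeed, the inequalities for larger indices give $\ell_{a+1}\ge2$ and $\sum_{b=a+1}^{p}\ell_b\le2\ell_{a+1}$, so the last display applies. This contradicts $\ell_0=1$. ∎

**Answering the query.** If the current pass spans more than one update, then $\kappa(G)\le j$ by Lemma 12. Otherwise every suspect has just been checked in the present graph. If one survived, then again $\kappa(G)\le j$.

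If none survived, then $T=\emptyset$. By the invariant, every component left by a separator of size at most $j$ meets $T_0$. So $\kappa(G)\le j$ if and only if at most $j$ vertices separate two nonadjacent vertices of $T_0$. This takes $O(j^2)$ calls to $\mathrm{MinSeparator}$, and completes the proof of Theorem 1. ∎
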